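\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\Afp}{\mathbb{A}_f^p}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lie}{Lie}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
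\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Weight two newforms and $p$-adic periods]{Weight two newforms and $p$-adic periods: rigidity of the local Galois representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a newform of weight two without complex multiplication that is special or supercuspidal at $p$ is determined, up to twist, by the restriction of its two-dimensional $p$-adic Galois representation to a decomposition group at $p$. In particular, the Mazur--Tate--Teitelbaum $\mc{L}$-invariant separates twist classes of weight two newforms, so for each $p$ it vanishes for at most one class. We deduce this from a transcendence theorem in the global counterpart of the local $p$-adic setting of Howe and Klevdal: a homomorphism between the special fibers of two abelian varieties over $\Qbar$ with real multiplication, the first without complex multiplication, lifts to characteristic zero as soon as it respects the Hodge filtration at a single embedding of the real field. The proof runs Baker's method along a Hecke orbit on an auxiliary Shimura variety, using a spectral gap to overcome the growth of the fields of definition along the orbit.
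\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complex abelian variety is determined up to isogeny by the position of its Hodge filtration relative to its rational homology. By results of Schneider, Cohen, and Shiga--Wolfart, the variety and this position are both algebraic only when there is complex multiplication (CM). In \cite{HK1}, Howe and Klevdal build a local $p$-adic version of this picture. Motives are replaced by admissible pairs, which over a $p$-adic field are essentially Fontaine's filtered $\varphi$-modules, and transcendence is measured over $p$-adic fields. They point out that a local theory cannot detect algebraic cycles, for which one needs a global structure on the cohomology of the special fiber, and that there should be a further theory in this global $p$-adic setting \cite[\S1.1]{HK1}, \cite[\S1.2]{HK2}. This paper concerns a basic question in that setting: how much of a motive over a number field is remembered by its local counterpart?

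The first example goes back to Serre \cite[IV.2.3]{Serre}. For an elliptic curve over $\QQ$ with multiplicative reduction at $p$ and Tate parameter $q$, the position of the Hodge filtration is the number $\mc{L}=\log_p q/\ord_p q$. Two curves with the same $\mc{L}$ have multiplicatively dependent Tate parameters, so they are isogenous over $\Qbar$. This argument is purely local, and it breaks down for a newform whose Hecke field has degree $d>1$. The attached abelian variety then has $d$ periods, and the two-dimensional Galois representation sees only one of them. Over $\Qpbar$ there is a $(d-1)$-dimensional family of abelian varieties sharing that one period. We will show that the members of this family defined over $\Qbar$ are nonetheless all isogenous.

\subsection{Rigidity results}
Fix a prime $p$ and an embedding $\Qbar\subseteq\Qpbar$. Newforms are cuspidal and normalized, of arbitrary level and nebentypus, and Galois conjugate newforms are counted as distinct. A newform $f=\sum a_n q^n$ of weight two and nebentypus $\epsilon$ gives a representation $\rho_f\colon\mf{G}_\QQ\to\GL_2(\Qpbar)$, which we normalize so that it occurs in the Tate module of an abelian variety. We say $f$ is \emph{special} at $p$ if its local component at $p$ is a twist of the Steinberg representation.

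\begin{maintheorem}\label{main.rigidity}
Let $f$ and $g$ be newforms of weight two. Suppose $f$ does not have CM and is special or supercuspidal at $p$. If $\rho_g|_{\mf{G}_{\QQ_p}}$ is a twist of $\rho_f|_{\mf{G}_{\QQ_p}}$ by a character, then $g$ is a twist of $f$ by a Dirichlet character.
\end{maintheorem}

Theorem \ref{theorem.gl2-type} is a version for abelian varieties of $\GL_2$-type over any number field.

\begin{example}
Neither hypothesis on $f$ can be dropped. All elliptic curves over $\QQ$ with good supersingular reduction at $p\geq 5$ have the same local representation. Also, Hecke characters of two different imaginary quadratic fields in which $p$ is inert can be chosen to agree on the units at $p$, and this gives unrelated supercuspidal CM forms whose local representations differ by an unramified twist.
\end{example}

If $f$ is special at $p$, then it does not have CM, and a twist of $\rho_f|_{\mf{G}_{\QQ_p}}$ is an extension of $\Qpbar$ by $\Qpbar(1)$. Its Kummer class $q_f$ has non-zero valuation, and
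\[ \mc{L}(f)=\log_p q_f/\ord_p q_f\in\Qpbar \]
is the $\mc{L}$-invariant of Mazur--Tate--Teitelbaum \cite{MTT}. It is the factor in the exceptional zero formula of Greenberg--Stevens \cite{GS}, and it is conjectured never to vanish. For elliptic curves this is the theorem of Barr\'e-Sirieix, Diaz, Gramain, and Philibert \cite{BDGP}.

\begin{maincorollary}\label{main.L}
Let $f$ and $g$ be newforms of weight two that are special at $p$.
\begin{enumerate}
\item $\mc{L}(f)=\mc{L}(g)$ if and only if $g$ is a twist of $f$.
\item The field $\QQ_p(\mc{L}(f))$ is generated over $\QQ_p$ by the numbers $a_\ell^2/\epsilon(\ell)$, for primes $\ell$ not dividing the level of $f$.
\item Among all such newforms, of all levels, at most one twist class has $\mc{L}(f)=0$. Moreover $\mc{L}(f)\neq0$ whenever some $a_\ell^2/\epsilon(\ell)$ is not in $\QQ_p$.
\end{enumerate}
\end{maincorollary}

\begin{remark}
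We cannot remove the possible exception in (3). Our method only sees differences of $\mc{L}$-invariants, which do not depend on the branch of the logarithm, so it cannot distinguish $0$ from other values.
\end{remark}

Theorem B of \cite{HK1} says, in the minuscule case, that a basic admissible pair over a $p$-adic field has CM exactly when its Hodge--Tate filtration is algebraic. In general this local CM need not come from a global one, as supersingular elliptic curves over $\QQ$ show. For supercuspidal forms it does.

\begin{maincorollary}\label{main.HT}
Let $f$ be a newform of weight two that is supercuspidal at $p$. The Hodge--Tate line in $\rho_f\otimes_{\Qpbar}\mathbb{C}_p$ is algebraic over $\breve{\QQ}_p$ if and only if $f$ has CM.
\end{maincorollary}

\subsection{Lifting homomorphisms}
These results come from a transcendence theorem for Hodge filtrations. Let $F$ be a totally real field. An abelian variety $A/\Qbar$ has \emph{real multiplication} by $F$ if $\dim A=[F:\QQ]$ and $F$ acts on $A$ up to isogeny. Let $A_0/\overline{\mathbb{F}}_p$ be the special fiber of its semiabelian model. It is either an abelian variety or a torus, since $F$ acts on the rational cocharacters of its toric part.

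The de Rham homology of $A$ over $\Qpbar$ is a direct sum of planes $H_\dR(A)_\sigma$, indexed by the embeddings $\sigma\colon F\to\Qbar$, and each contains a Hodge line $\Fil_\sigma(A)$. If $B$ also has real multiplication by $F$, then an $F$-linear homomorphism up to isogeny $v\colon A_0\to B_0$ has a de Rham realization $v_\dR$ (see \S\ref{ss.realizations}). By Serre--Tate theory or $p$-adic uniformization, $v$ lifts if and only if $v_\dR$ respects \emph{all} of the Hodge lines.

\begin{maintheorem}\label{main.lifting}
Let $A$ and $B$ be abelian varieties over $\Qbar$ with real multiplication by $F$, and suppose $A$ does not have CM. Let $v\in\Hom_F(A_0,B_0)$. If $v_\dR(\Fil_\sigma(A))\subseteq\Fil_\sigma(B)$ for one embedding $\sigma$, then $v$ lifts to $\Hom_F(A,B)$.
\end{maintheorem}

Here is the idea of the proof. The Hodge structure $\Hom_F(H_1(A),H_1(B))$ is of K3 type at each real place. After adding a large trivial summand $N$, it defines an algebraic point $x$ on a Shimura variety for a spin group over $F$. The definite group $R=\Spin(Fv\oplus N)$ acts on the special fiber at $x$. It therefore moves $x$ $p$-adically, and its rational points move $x$ to Hecke translates. The hypothesis on $v$ says that this motion stays in a leaf of an algebraic foliation. As in Baker's method, we construct a polynomial that vanishes to high order along the leaves at some Hecke translates, and then extrapolate.

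The difficulty is that the degree of a Hecke translate grows like a power of its level, which outweighs what a Schwarz lemma gains at one place. The summand $N$ is there to fix this. It makes $R$ so large that, for a suitable Hecke correspondence, almost every Galois conjugate of a translate shares its leaf with many other translates, well spread out along the orbit of $R$. The Schwarz lemma then applies at almost all conjugates, and the degree drops out.

\subsection{Related work}
For $F=\QQ$, Theorem \ref{main.lifting} is the classical lifting criterion. The closest earlier results we know for larger $F$ are those of Hida \cite{Hida} and Zhao \cite{Zhao} on local indecomposability in weight two. These correspond to the case where $B=A$ and $v$ is a Frobenius endomorphism, and are proved by different methods. The $p$-adic periods that compare cycles on a special fiber with algebraic de Rham cohomology were introduced by Andr\'e; see \cite{AF} for the conjectures about them. For computations of $\mc{L}$-invariants, see \cite{BP}.

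The proof combines several known ideas. The extrapolation scheme is Baker's \cite{Baker}, and the Shimura variety comes from the Kuga--Satake construction \cite{Deligne}. Our Schwarz lemma is of the type proved by Robba \cite{Robba}, with a count as in Oesterl\'e \cite{Oesterle}. The largeness of $R$ is a form of non-temperedness of the quotient by $R$ (cf.\ \cite{BK}), and the passage from large volume to a small operator norm is familiar from the ergodic theory of lattices \cite{GN}.

\subsection{Outline}
In \S\ref{s.prelim} we treat good and toric reduction in parallel. In \S\ref{s.shimura} we attach a Shimura variety, a foliation, and a Hecke orbit to a hypothetical counterexample to Theorem \ref{main.lifting}. The group theory is in \S\ref{s.lattices}, where the key points are Lemma \ref{lemma.many} and Proposition \ref{prop.mixing}. In \S\ref{s.transcendence} we prove Theorem \ref{main.lifting}, and in \S\ref{s.galois} we deduce the other results.

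\subsection{Notation}
We also fix $\Qbar\subseteq\mathbb{C}$. We write $C=\mathbb{C}_p$, with $|p|=p^{-1}$, $\ord_p p=1$, and $\log_p p=0$, and $\breve{\QQ}_p\subseteq C$ for the completed maximal unramified extension of $\QQ_p$. The absolute Galois group of $E$ is $\mf{G}_E$, and it carries its Haar probability measure. All $\Hom$ and $\End$ groups of semiabelian varieties are tensored with $\QQ$. We write $V^p$ for the rational prime-to-$p$ Tate module, $H_\dR$ for first de Rham homology, and $\Fil\subseteq H_\dR$ for the kernel of the map to the Lie algebra. The absolute logarithmic Weil height is $h$.

\section{Preliminaries}\label{s.prelim}

\subsection{Special fibers and their realizations}\label{ss.realizations}
Call an abelian variety $J/\Qpbar$ \emph{good} if $J_0$ is an abelian variety, and \emph{toric} if $J_0$ is a torus. In both cases $V^pJ$ and $H_\dR(J)$ are functorial in $J_0$. For good $J$, this is specialization together with the comparison with crystalline homology \cite{BO}.

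For toric $J$ we use the uniformization $J(C)=\mathbb{T}(C)/Y$; references are \cite[Chapters II--III]{FC} and \cite{CI}. Let $X(J)$ be the space of rational cocharacters of $\mathbb{T}$, or equivalently of $J_0$. The map $\ord_p$ identifies $Y\otimes\QQ$ with $X(J)$, and $\log_p$ then defines an endomorphism $\mc{L}_J$ of $X(J)\otimes\Qpbar$.

Fix a compatible system of roots of $p$. Then $C^\times$ is the product of the prime-to-$p$ roots of unity and the $\ZZ_{(p)}$-module $p^\QQ(1+\mf{m}_C)$. A finite index subgroup of $Y$ has coordinates in the second factor, so its elements have canonical prime-to-$p$ roots. These give
\begin{equation}\label{eq.etale}
V^pJ=X(J)\otimes\big(\Afp\oplus\Afp(1)\big).
\end{equation}
The universal vector extension of $J$ is the quotient of $(Y\otimes\mathbb{G}_a)\times\mathbb{T}$ by $Y$. Thus $H_\dR(J)=(Y\otimes\Qpbar)\oplus\Lie\mathbb{T}$, where the first summand is $\Fil$. We use the coordinates
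\begin{equation}\label{eq.dR}
X(J)\otimes\big(\Qpbar\oplus\Qpbar\big)\xrightarrow{\sim}H_\dR(J),\qquad(a,b)\mapsto(a,\mc{L}_Ja+b).
\end{equation}
They are horizontal for the Gauss--Manin connection when $Y\to\mathbb{T}$ varies analytically, and in them $\Fil$ is the graph of $-\mc{L}_J$. A homomorphism of special fibers acts on \eqref{eq.etale} and \eqref{eq.dR} through $X(J)$. This extends the usual action of homomorphisms of abelian varieties.

If $A$ is toric with real multiplication by $F$, then $X(A)$ is an $F$-line, and $\mc{L}_A$ is a tuple of scalars $\mc{L}_\sigma(A)$. For toric $A$ and $B$ and $v\neq0$, the hypothesis of Theorem \ref{main.lifting} says that $\mc{L}_\sigma(A)=\mc{L}_\sigma(B)$.

Now let $A$ and $B$ have real multiplication by $F$, and fix $F$-linear polarizations. Each realization of $A$ or $B$ is free of rank two over its coefficient ring tensored with $F$, and carries a perfect $F$-bilinear alternating form. An $F$-linear map $t$ from a realization of $A$ to that of $B$ thus has a determinant and an adjoint $t^\dagger$, with $t^\dagger t=tt^\dagger=\det t$.

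\begin{lemma}\label{lemma.norm}
There is a totally positive definite quadratic form $Q$ on the $F$-vector space $\Hom_F(A_0,B_0)$ such that the realizations of $v$ on $V^p$ and $H_\dR$ have determinant $Q(v)$. If $v\neq 0$, then $v$ is invertible, and $v^\dagger:=Q(v)v^{-1}$ realizes to the adjoint of $v$.
\end{lemma}
\begin{proof}
In the good case, let $v^\dagger$ be the adjoint for the polarizations. Then $v^\dagger v\in\End(A_0)$ acts on $V_\ell$ by an element of $F\otimes\QQ_\ell$, so it lies in $F$. It is totally positive for $v\neq0$ by the positivity of the Rosati involution. In the toric case, the polarization pairs the two summands of \eqref{eq.etale} or \eqref{eq.dR} through the monodromy pairing $b$ on $X$, which is positive definite. We define $Q(v)$ by $b_B(va,va')=b_A(Q(v)a,a')$. If $A$ and $B$ have different types, the space is zero.
\end{proof}

\subsection{Deformations}

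\begin{proposition}\label{prop.deformation}
Let $\mc{J}$ be a principally polarized abelian scheme over a smooth variety $S$ over a finite extension $\kk/\QQ_p$. Let $x\in S(\kk)$ and suppose $J=\mc{J}_x$ is good or toric. After enlarging $\kk$, every small enough closed polydisc $\mathbb{U}\subseteq S^{\mathrm{an}}$ around $x$ has the following properties.
\begin{enumerate}
\item The Gauss--Manin connection is trivial on $\mathbb{U}$, so the Hodge filtration defines a period map $\pi$ from $\mathbb{U}$ to a Grassmannian of $H_\dR(J)$.
\item The prime-to-$p$ torsion of $\mc{J}$ is constant over $\mathbb{U}_C$.
\item If $J$ is toric, then so are all fibers over $\mathbb{U}$. If $J$ is good, then so are all fibers over $\mathbb{U}$, and their polarized special fibers are identified with that of $J$, compatibly with (2).
\item For all $\gamma\in\End(J_0)$ in some $p$-adic neighborhood of $1$, if $y\in\mathbb{U}(\kk)$ and $\pi(y)=\gamma\pi(x)$, then there is a prime-to-$p$ quasi-isogeny $J\to\mc{J}_y$ inducing $\gamma$ on $V^pJ=V^p\mc{J}_y$.
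\end{enumerate}
\end{proposition}
\begin{proof}
Suppose $J$ is good. Enlarge $\kk$ so that $J$ has good reduction and a level structure of order prime to $p$ and at least $3$, and so that $\End(J_0)$ is defined over the residue field. The moduli scheme is of finite type, so over a small polydisc $\mc{J}$ extends to an abelian scheme over $\mc{O}_\kk\langle z\rangle$ that is constant modulo $p^2$. This gives (2) and (3), and (1) follows because de Rham homology is a crystal.

By rigidity \cite[\S1.1]{Katz}, the ring of endomorphisms of $J$ modulo $p^2$ is an order in $\End(J_0)$. Thus any $\gamma$ close to $1$ is a prime-to-$p$ quasi-isogeny from $J$ to $\mc{J}_y$ modulo $p^2$. If $\pi(y)=\gamma\pi(x)$, it respects the Hodge filtrations. It then lifts by the theorems of Grothendieck--Messing and Serre--Tate \cite[Chapter V]{Messing} and formal GAGA.

Suppose $J$ is toric. Near $x$ we have $\mc{J}_y=\mathbb{T}/q_y(Y)$, for a split torus $\mathbb{T}$ and an embedding $q_y$ depending analytically on $y$ \cite[Chapters III--IV]{FC}. Shrink so that the coordinates of $q_y/q_x$ lie in $1+p^2\mc{O}_\kk\langle z\rangle$. They then have analytic logarithms and prime-to-$p$ roots, so \eqref{eq.etale} and \eqref{eq.dR} give (1)--(3).

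If $\gamma$ is close to $1$, it preserves the $\ZZ_{(p)}$-lattices in $X(J)$ spanned by $Y$ and by the cocharacters of $\mathbb{T}$. We can then form
\[ u=(\gamma q_x\gamma^{-1})/q_y\in\Hom_\ZZ(Y,\mathbb{T}(\kk))\otimes\ZZ_{(p)}. \]
It is killed by $\ord_p$. It is also killed by $\log_p$, since $\pi(y)=\gamma\pi(x)$ says that $\mc{L}_{\mc{J}_y}=\gamma\mc{L}_J\gamma^{-1}$. If $\gamma\equiv1$ modulo $p^j$ on both lattices, then $(\gamma q_x\gamma^{-1})/q_x$ is a $p^j$-th power. So for $j$ large the coordinates of $u$ lie in $1+p^2\mc{O}_\kk$, where $\log_p$ is injective. Hence $u=1$, and $\gamma$ descends to the required quasi-isogeny.
\end{proof}

\section{A Hecke orbit on a Shimura variety}\label{s.shimura}

From here to the end of \S\ref{s.transcendence}, we suppose that $A$, $B$, $\sigma$, $v$ is a counterexample to Theorem \ref{main.lifting}. Unless we say otherwise, implied constants depend only on these data and on the choices made in this section.

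\subsection{The Shimura datum}
Let $V_A$ and $V_B$ be the rational Betti homologies of $A$ and $B$. As $A$ does not have CM, $\End_F(A)=F$, and $\Hom_F(A,B)$ has dimension at most one over $F$. Subtracting from $v$ its orthogonal projection to this space, we may assume that $v\neq0$ is orthogonal to $\Hom_F(A,B)$.

Equip $\Hom_F(V_A,V_B)$ with the quadratic form $\det$, and let $T$ be the orthogonal complement of $\Hom_F(A,B)$. It has dimension $3$ or $4$. At each real place it is the orthogonal sum of a positive definite space and the negative plane of conjugate-linear maps. The realizations of $v$ lie in those of $T$.

\begin{lemma}\label{lemma.span}
Let $\lambda\nmid p$ be a prime of $F$, and let $E$ be a number field over which $A$, $B$, and their homomorphisms are defined. The $\mf{G}_E$-orbit of $v_\lambda$ spans $T_\lambda$.
\end{lemma}
\begin{proof}
Let $H$ be the identity component of the Zariski closure of $\mf{G}_E$ in $\GL(V_\lambda A)\times\GL(V_\lambda B)$. By Faltings \cite{Faltings}, $H$ is reductive, acts absolutely irreducibly on $V_\lambda A$, and has invariants $\Hom_F(A,B)\otimes_FF_\lambda$ in $\Hom(V_\lambda A,V_\lambda B)$. In particular $H^{\mathrm{der}}$ surjects onto $\SL(V_\lambda A)$.

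If $H^{\mathrm{der}}$ contains $\SL(V_\lambda A)\times1$, then the orbit of the invertible map $v_\lambda$ spans the whole space of homomorphisms. Otherwise $H^{\mathrm{der}}$ is a copy of $\SL_2$ acting on both planes by its standard representation. The connected center acts on the two planes by the same character, because their determinants agree. Thus $\Hom(V_\lambda A,V_\lambda B)$ is the sum of an invariant line and an irreducible representation, and the latter is $T_\lambda$.
\end{proof}

Let $N=F^{12}$ with the sum of squares form, and set
\[ L=T\oplus N,\qquad L'=Fv\oplus N. \]
By Lemma \ref{lemma.norm}, $L'$ is totally positive definite of dimension $13$. It is not a subspace of $L$, but the realization of $v$ embeds $L'\otimes\Afp$ isometrically in $L\otimes\Afp$.

Let $M$ be the Clifford algebra of $\QQ^{12}$, with the inner product making its monomial basis orthonormal. Vectors of $\QQ^{12}$ act on $M$ by self-adjoint operators. Let $V=(V_A\oplus V_B)\otimes_\QQ M$ with its induced symplectic form. Then $(t,n)\in\Hom_F(V_A,V_B)\oplus N$ acts on $V$ by the self-adjoint operator
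\begin{equation}\label{eq.clifford}
\begin{pmatrix}0&t^\dagger\\ t&0\end{pmatrix}\otimes1+\begin{pmatrix}1&0\\0&-1\end{pmatrix}\otimes n,
\end{equation}
whose square is $\det t+n^2$. This defines an action of the Clifford algebra. It is faithful, since that algebra is central simple over $F$.

Let $G\subseteq\mathrm{Res}_{F/\QQ}\mathrm{GSpin}(L)$ be the subgroup where the spinor norm lies in $\mathbb{G}_m$. We obtain an embedding $G\hookrightarrow\mathrm{GSp}(V)$. At each real place, the complex structure on $V$ is the product of the two vectors in an oriented orthonormal basis of the negative plane of $T$. So the Hodge structure on $V$ factors through $G_{\mathbb{R}}$, and its conjugacy class is a Shimura datum of Hodge type. The component containing it is $\mc{D}=\prod_{\tau\colon F\to\mathbb{R}}\mc{D}_\tau$, where $\mc{D}_\tau$ is the space of negative planes in $L\otimes_{F,\tau}\mathbb{R}$.

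\subsection{Hecke translates}\label{ss.hecke}
Fix a self-dual lattice $V_\ZZ\subseteq V$ and an $\mc{O}_F$-lattice $L_\ZZ\subseteq L$. Let $K_p\subseteq G(\QQ_p)$ be the stabilizer of $V_\ZZ\otimes\ZZ_p$. Let $K^p\subseteq G(\Afp)$ be the group of elements that preserve both lattices and are trivial on $V_\ZZ$ modulo a fixed odd prime different from $p$. Put $K=K_pK^p$.

The Shimura variety $\mathrm{Sh}_K$ is smooth, and it is finite over the Siegel moduli space $\mc{A}_g$. It carries a principally polarized abelian scheme $\mc{J}$ with an action of $F$ up to isogeny. The Hodge structure on $V$ gives a point $x$ whose fiber $J$ is isogenous to $(A\times B)\otimes M$, so $x$ is algebraic. Let $S$ be the geometric component containing $x$. Fix a number field $E$, containing the conjugates of $F$, over which all of these objects are defined.

A point of the prime-to-$p$ tower $\mathrm{Sh}_{K_p}$ is determined by its polarized abelian variety up to prime-to-$p$ quasi-isogeny, together with the trivialization of $V^p$ \cite[Lemma 2.1.2]{Kisin}. Let $\tilde{x}$ be the lift of $x$ given by $V^pJ=V\otimes\Afp$. For $s\in\mf{G}_E$ we have $s(\tilde{x})=\tilde{x}\rho(s)$, where $\rho(s)\in K^p$ is the action of $s$ on $V^pJ$. The resulting action on $L\otimes\Afp$ is the natural one on $T$ and is trivial on $N$.

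Choose primes $\lambda_1,\lambda_2$ of $F$ with distinct odd residue characteristics different from $p$, such that for $i=1,2$:
\begin{itemize}
\item the completion $\Lambda_i$ of $L_\ZZ$ at $\lambda_i$ is self-dual, and its stabilizer $K_i$ in $G_i:=\Spin(L_{\lambda_i})$ is contained in $K$;
\item $\Lambda_i':=\mc{O}_{\lambda_i}v_{\lambda_i}\oplus\mc{O}_{\lambda_i}^{12}$ is self-dual and contained in $\Lambda_i$.
\end{itemize}
All but finitely many primes satisfy these conditions. Let $\mc{Y}_i$ be the set of lattices $G_i\Lambda_i$, and let $\mc{Y}=\mc{Y}_1\times\mc{Y}_2$. The orthogonal group $O(\Lambda_i)$ acts on $\mc{Y}_i$, so $\mf{G}_E$ acts on $\mc{Y}$. For $y_i\in\mc{Y}_i$, let $|y_i|$ be the least $j\geq0$ with $\lambda_i^j\Lambda_i\subseteq y_i$, and put $|y|=|y_1|+|y_2|$.

For $y=g(\Lambda_1,\Lambda_2)$ with $g\in G_1\times G_2$, let $x_y$ be the image of $\tilde{x}g$ in $\mathrm{Sh}_K$. It lies in $S(\Qbar)$ by strong approximation, and
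\begin{equation}\label{eq.galois}
s(x_y)=x_{sy}\qquad(s\in\mf{G}_E).
\end{equation}

Let $\mc{A}_g^*$ be the minimal compactification of $\mc{A}_g$ over $\mc{O}_E$ \cite[Theorem V.2.3]{FC}. Let $\mc{S}$ be the normalization, in the function field of $S$, of the closure of the image of $S$. It is finite over $\mc{A}_g^*$, and $S$ is open in its generic fiber. Fix an embedding $\mc{S}\subseteq\mathbb{P}^n_{\mc{O}_E}$ by a power of the Hodge bundle.

The fiber of $\mc{J}$ at $x_y$ is isogenous to $J$ by an isogeny of degree $\exp(O(1+|y|))$. An isogeny changes the Faltings height by at most half the logarithm of its degree. The Weil height agrees with a multiple of the Faltings height up to a logarithmic error \cite{Faltings}, \cite[\S V.4]{FC}. Therefore
\begin{equation}\label{eq.height}
h(x_y)\ll1+|y|.
\end{equation}

\subsection{The foliation and the analytic orbits}\label{ss.orbits}
Let $\mc{F}\subseteq T_S$ be the kernel of the Kodaira--Spencer map for the $\sigma$-component of the de Rham homology of $\mc{J}$. It is defined over $E$. On $\mc{D}$ it is the tangent bundle to the fibers of $\mc{D}\to\mc{D}_\sigma$. Thus it is an integrable subbundle, it is preserved by Hecke correspondences, and $\operatorname{rank}\mc{F}<\dim S$.

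Let $R=\Spin(L')$, a group over $F$, and let $R_i=R(F_{\lambda_i})\subseteq G_i$. Choose a small lattice $\mf{r}=\ZZ_p^\delta$ in the Lie algebra of $R(F\otimes\QQ_p)$, and let $\mathbb{B}$ be the closed unit polydisc with $\ZZ_p$-points $\mf{r}$. We take $\mf{r}$ small enough that $\exp$ converges on $\mathbb{B}$ and that the sets
\[ R_p(m)=\exp(p^{m+1}\mf{r})\qquad(m\geq0) \]
are torsion-free groups, normal in $R_p(0)$, whose cosets correspond under $\log$ to the cosets of $p^{m+1}\mf{r}$ in $p\mf{r}$.

Let $\Gamma\subseteq R(F)$ be the group of elements that lie in $R_p(0)$ at $p$ and in $K$ away from $p$, $\lambda_1$, and $\lambda_2$. It acts on $\mc{Y}$. Since $R$ is totally definite, $\Gamma$ is a torsion-free cocompact lattice in $R_p(0)\times R_1\times R_2$. Since $R_1$ and $R_2$ are not compact, strong approximation \cite[Theorem 7.12]{PR} shows that $\Gamma$ is dense in both $R_p(0)\times R_1$ and $R_p(0)\times R_2$.

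\begin{proposition}\label{prop.orbits}
If $\mf{r}$ is small enough, then for every $y\in\mc{Y}$ there is an analytic map $\phi_y\colon\mathbb{B}\to S^{\mathrm{an}}$, defined over a finite extension of $\QQ_p$, such that:
\begin{enumerate}
\item $\phi_y(\log\gamma)=x_{\gamma y}$ for all $\gamma\in\Gamma$;
\item $\phi_y$ is tangent to $\mc{F}$;
\item $\phi_y$ has homogeneous coordinates $\phi_{y,0},\dots,\phi_{y,n}\in\mc{O}_C\langle z_1,\dots,z_\delta\rangle$ with $\max_j|\phi_{y,j}(0)|=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Proposition \ref{prop.deformation} at $x$. The de Rham realization $L_\dR$ of $L$ acts on $H_\dR(J)$ by \eqref{eq.clifford}. Let $\check{\mc{D}}$ be the orbit of $\Fil(J)$ under $\Spin(L_\dR)$, a variety over $E$. The Taylor expansion of $\pi$ at $x$ is defined over $E$, and it is also the expansion of the complex period map. So $\pi$ maps $\mathbb{U}$ to $\check{\mc{D}}$ and is \'etale at $x$. We shrink $\mathbb{U}$ so that $\pi$ is an open immersion.

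Formula \eqref{eq.clifford} also defines an action of the Clifford algebra of $L'$ on $J_0$ up to isogeny. By Lemma \ref{lemma.norm}, its realization on $V^p$ is given by $L'\otimes\Afp\subseteq L\otimes\Afp$, and its de Rham realization maps $\mathrm{Res}_{F/\QQ}R$ into $\Spin(L_\dR)$. For $\mf{r}$ small we can therefore define
\[ \phi\colon\mathbb{B}\to\mathbb{U},\qquad\phi(z)=\pi^{-1}\big(\exp(-z)\Fil(J)\big). \]
By hypothesis $v$ respects $\Fil_\sigma$, hence so does $v^\dagger$. The space $N$ acts by endomorphisms of $J$. So the whole Clifford algebra of $L'$ preserves $\Fil_\sigma(J)$. Thus $\Fil_\sigma$ is horizontal along $\phi$, that is, $\phi$ is tangent to $\mc{F}$.

By Proposition \ref{prop.deformation}(2), $\phi$ lifts to a map $\tilde\phi$ to the prime-to-$p$ tower with $\tilde\phi(0)=\tilde{x}$. For $y=g(\Lambda_1,\Lambda_2)$, let $\phi_y$ be the image of $\tilde\phi\cdot g$ in $S$. It satisfies (2). For $\mf{r}$ small and $\gamma\in\Gamma$, Proposition \ref{prop.deformation}(4) gives a prime-to-$p$ quasi-isogeny $J\to\mc{J}_{\phi(\log\gamma)}$ inducing $\gamma^{-1}$ on $V^p$. It preserves the Weil pairings, hence the polarizations. Thus $\tilde\phi(\log\gamma)=\tilde{x}\gamma$, with $\gamma$ viewed in $G(\Afp)$, and this gives (1).

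By Proposition \ref{prop.deformation}(3), all points in the image of $\phi_y$ have the same reduction in $\mc{A}_g^*(\overline{\mathbb{F}}_p)$; in the toric case it is the zero-dimensional cusp. So they have only finitely many reductions in $\mc{S}(\overline{\mathbb{F}}_p)$. Choose a linear form $l$ with integral coefficients that vanishes at none of these. The functions $\phi_{y,j}=\phi_y^*(X_j/l)$ then satisfy (3).
\end{proof}

\section{Lattices and equidistribution}\label{s.lattices}

\subsection{A family of lattices}\label{ss.spheres}
In this subsection we fix $i\in\{1,2\}$ and write $\Lambda=\Lambda_i$, $\Lambda'=\Lambda_i'$, and $\mc{O}=\mc{O}_{\lambda_i}$. Let $\varpi$ be a uniformizer, let $q=|\mc{O}/\varpi|$, and let $K_i'=K_i\cap R_i$. Recall that $\Lambda'$ is an orthogonal summand of $\Lambda$, of rank $13$ and corank at most $3$.

For an isotropic direct summand $W\subseteq\Lambda$ and $k\geq0$, set
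\[ \Lambda(W,k)=\varpi^{-2k}W+\{w\in\Lambda:(w,W)\subseteq\varpi^{2k}\mc{O}\}. \]
If $W^*$ is an isotropic summand dual to $W$, let $a(W,W^*)$ act by $\varpi^{-2}$ on $W$, by $\varpi^2$ on $W^*$, and trivially on their orthogonal complement. It lifts to $G_i$ as the value at $\varpi$ of a cocharacter, and $\Lambda(W,k)=a(W,W^*)^k\Lambda$.

Let $\Sigma_k\subseteq\mc{Y}_i$ be the set of $\Lambda(W,k)$ with $W$ of rank $4$, and let $\nu_k$ be the uniform probability measure on $\Sigma_k$. Both are invariant under $O(\Lambda)$, hence under $\mf{G}_E$. By Witt's theorem $\Sigma_k=K_ia^k\Lambda$, for a fixed $a=a(W,W^*)$. We have $|\Sigma_k|\to\infty$, $\log|\Sigma_k|\ll k$, and $|y|=2k$ for $y\in\Sigma_k$.

The rank $4$ is chosen to exceed the corank of $\Lambda'$. This has the following effect.

\begin{lemma}\label{lemma.many}
For every $y\in\Sigma_k$, the set $\Theta_y=\{r\in R_i:ry\in\Sigma_k\}$ is a finite union of at least $q^{2k}$ cosets $K_i'r$.
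\end{lemma}
\begin{proof}
The set is compact and left $K_i'$-invariant. Write $y=\Lambda(W,k)$. Since $\Lambda/\Lambda'$ is free of rank at most $3$, there is a primitive vector $e_0\in W\cap\Lambda'$. Complete it to a hyperbolic pair $(e_0,e_0^*)$ in $\Lambda'$. Let $W_0\subseteq W$ be the orthogonal of $e_0^*$, so that $W=\mc{O}e_0\oplus W_0$. For every hyperbolic pair $(e,e^*)$ in $\Lambda'$ that is orthogonal to $W_0$, we have $a(e,e^*)\in R_i$ and
\[ a(e,e^*)^k\Lambda(W_0,k)=\Lambda(\mc{O}e\oplus W_0,k)\in\Sigma_k. \]
For the pair $(e_0,e_0^*)$, this lattice is $y$.

The orthogonal of $W_0$ in $\Lambda'$ is a summand of corank at most $3$, so it contains a self-dual sublattice of rank at least $7$. In particular it contains two mutually orthogonal hyperbolic pairs $(e_1,e_1^*)$ and $(e_2,e_2^*)$. For $t\in\mc{O}$, the element
\[ r_t=a(e_1,e_1^*+te_2^*)^k\,a(e_0,e_0^*)^{-k} \]
lies in $\Theta_y$. The coset $K_i'r_t$ determines $r_t^{-1}\Lambda$. It therefore determines the lattice $\Lambda(\mc{O}(e_1^*+te_2^*),k)$, and so it determines $t$ modulo $\varpi^{2k}$.
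\end{proof}

The next two lemmas let us pass from $\nu_0$ to $\nu_j$ in $O(j)$ bounded steps, using only $R_i$ and the Galois group.

\begin{lemma}\label{lemma.generation}
The group $G_i$ is generated by the $\mf{G}_E$-conjugates of $R_i$.
\end{lemma}
\begin{proof}
Choose a hyperbolic pair $(e,e^*)$ in $N_{\lambda_i}$. For $w\in L_{\lambda_i}$ orthogonal to this pair, the elements $1+ew$ and $1+e^*w$ of the Clifford algebra lie in $G_i$ and depend additively on $w$. They form the unipotent radicals of two opposite parabolic subgroups, so they generate the simply connected group $G_i$ (\cite[Proposition 6.2]{BT}, \cite[Theorem 7.6]{PR}). They lie in a conjugate of $R_i$ if $w\in N_{\lambda_i}$, or if $w$ is a multiple of a Galois conjugate of $v_{\lambda_i}$. By Lemma \ref{lemma.span}, every $w$ is a sum of such vectors.
\end{proof}

\begin{lemma}\label{lemma.steps}
There are an open subgroup $I\subseteq K_i$, finite subsets $\Delta,\Delta'\subseteq G_i$, and $I$-invariant probability measures $\kappa_j$ on $\Sigma_j$ with the following property. For all $j\geq0$, $\kappa_{j+1}$ is the average of the $g\kappa_j$ for $g\in\Delta$, and $\nu_j$ is the average of the $g\kappa_j$ for $g\in\Delta'$.
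\end{lemma}
\begin{proof}
Let $I$ be the first congruence subgroup of $K_i$, and let $\kappa_j$ be the uniform measure on $Ia^j\Lambda$. The Iwahori factorization gives $I=I^+I^-$, with $aI^+a^{-1}\subseteq I^+$ and $a^{-1}I^-a\subseteq I^-$. Hence $aIa^j\Lambda\subseteq Ia^{j+1}\Lambda$, so the average of $a\kappa_j$ over $I$ is $\kappa_{j+1}$. We take $\Delta$ to be the set of $ua$, for $u$ in a set of representatives of $I/(I\cap aIa^{-1})$. We take $\Delta'$ to be a set of representatives of $K_i/I$.
\end{proof}

\subsection{Equidistribution along the leaves}
Let $\Omega=R_p(0)\times R_2$, with a fixed Haar measure. The next statement also holds with the indices $1$ and $2$ exchanged.

\begin{proposition}\label{prop.mixing}
There is a $c_1>0$ with the following property. Let $U\subseteq\Omega$ be a compact open subgroup, and let $\psi\colon\Omega\times\mc{Y}_1\to[0,1]$ satisfy $\psi(\gamma\omega u,\gamma y)=\psi(\omega,y)$ for all $\gamma\in\Gamma$ and $u\in U$. Then for all $\omega,\omega'\in\Omega$ and $k\geq0$,
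\[ \left|\int\psi(\omega,y)\,d\nu_k(y)-\int\psi(\omega',y)\,d\nu_k(y)\right|\ll\vol(U)^{-1/2}\exp(-c_1k). \]
\end{proposition}
\begin{proof}
It suffices to prove the bound with $\nu_k$ replaced by the uniform measure on $\Sigma_k\cap R_1y_0$, for $y_0\in\Sigma_k$. Normalize the Haar measure on $R_1$ by $\vol(K_1')=1$, and let $\beta$ be the uniform probability measure on $\Theta=\Theta_{y_0}$. The image of $\beta$ under $r\mapsto ry_0$ is the measure in question.

Let $\Pi$ be the representation of $R_1$ by right translation on the $L^2$ space of the compact quotient $\mc{X}=\Gamma\backslash(\Omega\times R_1)$. Let $\Pi_0$ be the orthogonal complement of the constants. Since $\Gamma$ is dense in $\Omega$, $\Pi_0$ has no non-zero invariant vector. The group $R_1$ is simply connected and almost simple of rank at least two, so we can apply the uniform decay of matrix coefficients \cite{Oh}. It provides an exponent $b<\infty$ and a function $\Xi\in L^b(R_1)$ such that $|\langle\Pi_0(r)\xi,\xi\rangle|\leq\Xi(r)$ for every $K_1'$-fixed unit vector $\xi$.

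As $\beta$ is left $K_1'$-invariant, the norm of $\Pi_0(\beta)^*$ can be computed on such vectors. H\"older's inequality and Lemma \ref{lemma.many} give
\[ \|\Pi_0(\beta)\|^2\leq\iint\Xi(r'r^{-1})\,d\beta(r')\,d\beta(r)\leq\|\Xi\|_b\vol(\Theta)^{-1/b}\ll q^{-2k/b}. \]

Now $\tilde\psi(\omega,r)=\psi(\omega,ry_0)$ is a function on $\mc{X}$ with $L^2$ norm $O(1)$. The integrals to be compared are the values of $\Pi(\beta)\tilde\psi$ at $(\omega,1)$ and $(\omega',1)$. This function is within $O(q^{-k/b})$ of a constant in $L^2$ norm. It is also invariant under $U\times K_1'$, whose orbits in $\mc{X}$ have measure $\vol(U)$ because $\Gamma$ is torsion-free. So it is everywhere within $O(\vol(U)^{-1/2}q^{-k/b})$ of that constant.
\end{proof}

\subsection{Equidistribution in the Shimura variety}
The following takes the place of a zero estimate.

\begin{lemma}\label{lemma.density}
Let $Z\subsetneq S$ be a closed subvariety. The proportion of $y\in\Sigma_k\times\{\Lambda_2\}$ with $x_y\in Z$ tends to $0$ as $k\to\infty$.
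\end{lemma}
\begin{proof}
Let $\Gamma_0=\Spin(L)(F)\cap K$. By strong approximation, these $x_y$ are, with multiplicity, the images in $S(\mathbb{C})$ of the points of a Hecke translate
\[ \Gamma_0\backslash\Gamma_0g_k\Gamma_0\subseteq\Gamma_0\backslash\Spin(L\otimes_\QQ\mathbb{R}) \]
of degree $|\Sigma_k|$. For a $\QQ$-simple group with connected non-compact real points, the Hecke translates of any point equidistribute as the degree tends to infinity \cite{COU}, \cite[Theorem 1.2]{EO}. The preimage of $Z(\mathbb{C})$ is closed and has measure zero, so the lemma follows.
\end{proof}

\section{Transcendence}\label{s.transcendence}

\subsection{The auxiliary polynomial}
For a homogeneous polynomial $P\in\mc{O}_E[X_0,\dots,X_n]$, let $\|P\|$ be the maximum, over the complex embeddings of $E$, of the sum of the absolute values of its coefficients. For $z\in S(\Qbar)$, let $\ord_zP$ be the order of vanishing of $P$ along the formal leaf of $\mc{F}$ through $z$.

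Pull $\mc{F}$ back to a foliation on the punctured affine cone over $S$, containing the Euler vector field. The derivations of the homogeneous coordinate ring of $\mc{S}_E$ that are tangent to this foliation form a finitely generated graded module. They span the foliation at each point, since we can clear the denominator of a local section. Lift a homogeneous generating set, after scaling, to homogeneous derivations $\partial_1,\partial_2,\dots$ of $\mc{O}_E[X_0,\dots,X_n]$. For a word $\partial_w$ of length $j$ in these derivations:
\begin{enumerate}
\item[(i)] $\ord_z\partial_wP\geq\ord_zP-j$, and $\ord_zP$ is the least length of a word with $\partial_wP(z)\neq0$;
\item[(ii)] if $\deg P=D\geq2$ and $j\leq D$, then $\deg\partial_wP\ll D$ and $\log\|\partial_wP\|\leq\log\|P\|+O(D\log D)$.
\end{enumerate}

\begin{lemma}\label{lemma.auxiliary}
For every $k_0\geq1$ there is a homogeneous $P\in\ZZ[X_0,\dots,X_n]$ of some degree $D\geq2$, not identically zero on $S$, such that $\log D\ll k_0$, $\log\|P\|\ll Dk_0$, and
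\[ \ord_{x_y}P\geq D\quad\text{for all }y\in\Sigma_{k_0}\times\{\Lambda_2\}. \]
\end{lemma}
\begin{proof}
We look for $P$ in the span of a maximal set $\mc{M}$ of monomials of degree $D$ that are linearly independent on $S_{\Qbar}$. Thus $|\mc{M}|\gg D^{\dim S}$. At each $x_y$, choose $\operatorname{rank}\mc{F}$ of the derivations that form a basis of the foliation together with the Euler field. The Euler field acts on $P$ by a scalar, so it suffices to impose $\partial_wP(x_y)=0$ for the ordered words of length less than $D$ in the chosen derivations. This is at most $D^{\dim S-1}$ linear equations for each $y$. By (ii) and \eqref{eq.height}, each has height $O(D(\log D+k_0))$.

By \eqref{eq.galois} the space of solutions is defined over $E$. The intersection of its conjugates is defined over $\QQ$, and it is cut out by at most $[E:\QQ]\,|\Sigma_{k_0}|D^{\dim S-1}$ equations with the same height bound. Take $D$ to be a large constant multiple of $|\Sigma_{k_0}|$, so that this number is at most $|\mc{M}|/2$. The intersection then has dimension at least $|\mc{M}|/2$ and height $O(|\mc{M}|Dk_0)$. By Siegel's lemma in the form of \cite{BV}, it contains a non-zero integral vector whose height is at most its own height divided by its dimension.
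\end{proof}

We fix $k_0$, to be chosen large at the end, and take $P$ and $D$ as in the lemma. \emph{No implied constant below depends on $k_0$.} Define
\[ o\colon\mc{Y}\to[0,1],\qquad o(y)=\min\big(1,\ord_{x_y}(P)/D\big). \]
This function is $\mf{G}_E$-invariant by \eqref{eq.galois}. For $m\geq0$, define
\[ o_m(y)=p^{-m\delta}\sum_{\alpha\in R_p(0)/R_p(m)}\ \max_{\gamma\in\Gamma\cap\alpha}o(\gamma y). \]
It measures how well the zeros of $P$ are spread along the analytic orbit through $x_y$.

\subsection{A Schwarz lemma and the product formula}

\begin{lemma}\label{lemma.schwarz}
Let $u\in\mc{O}_C\langle z_1,\dots,z_\delta\rangle$ and $m\geq0$. Suppose each coset $\alpha\in p\ZZ_p^\delta/p^{m+1}\ZZ_p^\delta$ contains a point where $u$ vanishes to order at least $n_\alpha$. If $\bar{n}$ is the average of the $n_\alpha$, then $|u(0)|\leq p^{-p^m\bar{n}}$.
\end{lemma}
\begin{proof}
We may assume $u\neq0$. For a polydisc $\mf{b}=z_0+p^j\mc{O}_C^\delta$ with $z_0\in\ZZ_p^\delta$, scale $u(z_0+p^jz)$ to have Gauss norm one. Let $\bar{u}$ be its reduction and let $d(\mf{b})$ be the total degree of $\bar{u}$. If $u$ vanishes to order $n$ at a point of $\mf{b}$, then $d(\mf{b})\geq n$.

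For $t\in\mathbb{F}_p^\delta$, let $\mf{b}_t\subseteq\mf{b}$ be the corresponding polydisc of radius $p^{-j-1}$, and let $\mu_t$ be the multiplicity of $\bar{u}$ at $t$. In the expansion of the scaled series at the center of $\mf{b}_t$, some coefficient of degree $\mu_t$ is a unit. On $\mf{b}_t$ this term is strictly larger than every term of higher degree, so $d(\mf{b}_t)\leq\mu_t$. The Schwartz--Zippel lemma with multiplicities \cite{DKSS} gives $\sum_t\mu_t\leq p^{\delta-1}d(\mf{b})$. So the average of the $d(\mf{b}_t)$ is at most $d(\mf{b})/p$.

Iterating $m$ times gives $d(p\mc{O}_C^\delta)\geq p^m\bar{n}$. Thus the supremum of $|u|$ on $p\mc{O}_C^\delta$ is the size of a term of degree at least $p^m\bar{n}$. As the coefficients of $u$ are integral, it is at most $p^{-p^m\bar{n}}$.
\end{proof}

\begin{proposition}\label{prop.liouville}
For all $y\in\mc{Y}$ and $m\geq0$,
\[ \int_{\mf{G}_E}\max\big(0,o_m(sy)-o(y)\big)\,ds\ll p^{-m}(k_0+|y|). \]
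\end{proposition}
\begin{proof}
We may assume $o(y)<1$. Choose a word of length $Do(y)$ such that $P'=\partial_wP$ does not vanish at $x_y$. For $z\in\mathbb{P}^n(\Qbar)$, write $|P'|(z)=|P'(z)|/\max_j|z_j|^{\deg P'}$ for the normalized $p$-adic absolute value.

Let $s\in\mf{G}_E$, and let $u$ be the series obtained by evaluating $P'$ on the homogeneous coordinates of $\phi_{sy}$. By Proposition \ref{prop.orbits}(3) and \eqref{eq.galois}, $u$ is integral and $|u(0)|=|P'|(s(x_y))$. Since $\phi_{sy}$ is tangent to $\mc{F}$, it maps the formal neighborhood of $\log\gamma$ into the formal leaf through $x_{\gamma sy}$, for each $\gamma\in\Gamma$. By (i), $u$ vanishes at $\log\gamma$ to order at least $D(o(\gamma sy)-o(y))$. Lemma \ref{lemma.schwarz} now gives
\[ -\log|P'|(s(x_y))\geq(\log p)\,p^mD\max\big(0,o_m(sy)-o(y)\big). \]

On the other hand, the normalized absolute value of $P'$ at $x_y$ is at most $1$ at every finite place, and at most $\|P'\|$ at every infinite place. By the product formula,
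\[ \int_{\mf{G}_E}-\log|P'|(s(x_y))\,ds\leq[E:\QQ]\big(h(x_y)\deg P'+\log\|P'\|\big)\ll D(k_0+|y|). \]
The last step uses (ii), \eqref{eq.height}, and Lemma \ref{lemma.auxiliary}. We conclude by comparing the two inequalities.
\end{proof}

Note that the degree of $x_y$ does not appear in this estimate.

\subsection{Extrapolation}
For a finitely supported probability measure $\kappa$ on $\mc{Y}_2$, let $|\kappa|$ be the maximum of $|y_2|$ on its support, and put
\[ \Phi_k(\kappa)=\iint o(y_1,y_2)\,d\nu_k(y_1)\,d\kappa(y_2). \]

\begin{proposition}\label{prop.extrapolation}
There is a $c>0$ with the following property. For $g\in G_2$, an open subgroup $I\subseteq O(\Lambda_2)$, an $I$-invariant $\kappa$, and $k\geq k_0$,
\[ |\Phi_k(g\kappa)-\Phi_k(\kappa)|\ll_{g,I}(k+|\kappa|)\exp(-ck). \]
\end{proposition}
\begin{proof}
Put $c=c_1/\delta$. Consider the isometries $g$ of $L_{\lambda_2}$ that preserve $\mc{Y}_2$ and satisfy, for all $I$, $\kappa$, and $k$ as above,
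\begin{equation}\label{eq.one-sided}
\Phi_k(\kappa)\leq\Phi_k(g\kappa)+O_{g,I}\big((k+|\kappa|)\exp(-ck)\big).
\end{equation}
This set is closed under products, because $g\kappa$ is invariant under $gIg^{-1}\cap O(\Lambda_2)$ and $|g\kappa|\leq|\kappa|+O_g(1)$. It contains the image of $\mf{G}_E$, because $o$ and $\nu_k$ are Galois invariant. We claim that it contains the image of $R_2$. Given this, it contains the image of $G_2$ by Lemma \ref{lemma.generation}, and the proposition follows by applying \eqref{eq.one-sided} to $g$ and $g^{-1}$.

So let $r\in R_2$ and $m\geq0$. For $\omega=(\omega_p,\omega_2)\in\Omega$ and $y_1\in\mc{Y}_1$, set
\[ \psi(\omega,y_1)=\int\max_{\substack{\gamma\in\Gamma\\ \gamma\omega_p\in R_p(m)}}o(\gamma y_1,\gamma\omega_2y_2)\,d\kappa(y_2). \]
This function is left $\Gamma$-invariant. It is right invariant under the product $U$ of $R_p(m)$ and the preimage of $I$ in $R_2$, and $\vol(U)\gg_Ip^{-m\delta}$. Taking $\gamma=1$ shows that $\int\psi(1,y_1)\,d\nu_k\geq\Phi_k(\kappa)$. The average of $\psi((\omega_p,r),y_1)$ over $\omega_p\in R_p(0)$ is $\int o_m(y_1,ry_2)\,d\kappa$. Writing $\mu=\nu_k\times r\kappa$, we obtain from Proposition \ref{prop.mixing}
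\[ \Phi_k(\kappa)\leq\int o_m\,d\mu+O_I\big(p^{m\delta/2}\exp(-c_1k)\big). \]

The measure $\mu$ is invariant under an open subgroup of $\mf{G}_E$ that depends only on $r$ and $I$. Averaging over that subgroup and applying Proposition \ref{prop.liouville} gives
\[ \int o_m\,d\mu\leq\int o\,d\mu+O_{r,I}\big(p^{-m}(k+|\kappa|)\big). \]
Finally $\int o\,d\mu=\Phi_k(r\kappa)$. Taking $m$ maximal with $p^m\leq\exp(ck)$, and noting that $\delta\geq2$, we obtain \eqref{eq.one-sided} for $r$.
\end{proof}

\subsection{Proof of Theorem \ref{main.lifting}}
Let $\Psi(j,k)$ be the average of $o$ over $\Sigma_j\times\Sigma_k\subseteq\mc{Y}_1\times\mc{Y}_2$. By Lemma \ref{lemma.auxiliary}, $\Psi(k_0,0)=1$.

Apply Proposition \ref{prop.extrapolation} to the measures $\kappa_0=\nu_0,\kappa_1,\dots,\kappa_j$ of Lemma \ref{lemma.steps}. Only one open subgroup and finitely many elements $g$ occur. So for $k\geq k_0$ and $0\leq j\leq2k$,
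\[ |\Psi(k,j)-\Psi(k,0)|\ll k^2\exp(-ck). \]
Exchanging the two primes, and decreasing $c$ if necessary, gives the same bound for $|\Psi(j,k)-\Psi(0,k)|$. Following the chain
\[ (k,0)\longrightarrow(k,2k)\longrightarrow(0,2k)\longrightarrow(4k,2k)\longrightarrow(4k,0), \]
we find $|\Psi(4k,0)-\Psi(k,0)|\ll k^2\exp(-ck)$ for all $k\geq k_0$.

The implied constant does not depend on $k_0$. We may therefore choose $k_0$ so large that these errors, summed over $k=4^jk_0$ for $j\geq0$, total less than $1/2$. Then $\Psi(4^jk_0,0)\geq1/2$ for all $j$. So $P$ vanishes at $x_y$ for at least half of the $y\in\Sigma_{4^jk_0}\times\{\Lambda_2\}$, for every $j$. Since $P$ is not identically zero on $S$, this contradicts Lemma \ref{lemma.density}. \qed

\section{Galois representations and $\mc{L}$-invariants}\label{s.galois}

We now release the notation of \S\S\ref{s.shimura}--\ref{s.transcendence}.

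\subsection{Abelian varieties of $\GL_2$-type}
Let $E\subseteq\Qbar$ be a number field and let $\mf{D}\subseteq\mf{G}_E$ be the decomposition group given by $\Qbar\subseteq\Qpbar$. We say that an abelian variety $\mc{A}/E$ is of \emph{$\GL_2$-type} if a totally real or CM field $K\subseteq\Qbar$ acts on it over $E$, up to isogeny, making $\Lie\mc{A}$ free of rank one over $K\otimes E$. We put
\[ \rho_{\mc{A}}=V_p\mc{A}\otimes_{K\otimes\QQ_p}\Qpbar. \]
We can enlarge $K$ to $K'$, replacing $\mc{A}$ by $\mc{A}\otimes_KK'$, without changing $\rho_{\mc{A}}$.

\begin{lemma}\label{lemma.real}
After enlarging $K$ to a CM field with maximal real subfield $F$, there is an abelian variety $A/\Qbar$ with real multiplication by $F$ such that $\mc{A}_{\Qbar}$ is $K$-linearly isogenous to $A\otimes_FK$.
\end{lemma}
\begin{proof}
We may assume $K$ is CM. Choose a polarization inducing complex conjugation on $K$. It gives a Hermitian form $b$ on the $K$-plane $V=H_1(\mc{A},\QQ)$. By the condition on $\Lie\mc{A}$, $b$ has signature $(1,1)$ at every place, and $\bigwedge^2_KV$ has Hodge type $(-1,-1)$. Fix a non-zero alternating $K$-bilinear form $b'$ on $V$. The conjugate-linear map $\iota$ with $b(w,w')=b'(w,\iota w')$ is then a morphism of Hodge structures. Diagonalizing $b$ shows that $\iota^2$ is a totally positive element of $F$. After adjoining its square root and rescaling, we have $\iota^2=1$. We take $A$ to be the abelian subvariety with homology $V^{\iota=1}$.
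\end{proof}

\begin{theorem}\label{theorem.gl2-type}
Let $\mc{A}$ and $\mc{B}$ be abelian varieties of $\GL_2$-type over $E$. Suppose that $\rho_{\mc{A}}$ is irreducible on every open subgroup of $\mf{G}_E$. Suppose also that the Weil--Deligne representation of $\rho_{\mc{A}}|_{\mf{D}}$ is irreducible or has non-zero monodromy operator. Let $u\colon\rho_{\mc{A}}|_{\mf{D}}\to\rho_{\mc{B}}|_{\mf{D}}\otimes\chi$ be an isomorphism, for a character $\chi$ of $\mf{D}$. Then $\chi$ extends to a finite order character of $\mf{G}_E$ for which $u$ is $\mf{G}_E$-equivariant.
\end{theorem}
\begin{proof}
It suffices to show that $u\colon\rho_{\mc{A}}\to\rho_{\mc{B}}$ is equivariant for an open subgroup of $\mf{G}_E$. Indeed, by Schur's lemma the maps with this property then form a line, on which $\mf{G}_E$ acts by a character of finite order.

Apply Lemma \ref{lemma.real} with a common field $K$ to obtain $A$ and $B$, and let $\sigma$ be the inclusion $F\subseteq\Qbar$. On an open subgroup, $\rho_{\mc{A}}$ and $\rho_{\mc{B}}$ are the $\sigma$-components of $V_pA$ and $V_pB$. So $A$ does not have CM, and comparing determinants shows that $\chi$ has finite order.

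\emph{Non-zero monodromy.} Here $A$ and $B$ are toric. Over a large finite extension $\kk/\QQ_p$, the character $\chi$ is trivial, and both representations are extensions of $\Qpbar$ by $\Qpbar(1)$. With the identifications of \S\ref{ss.realizations}, their Kummer classes have valuation $1$ and logarithms $\mc{L}_\sigma(A)$ and $\mc{L}_\sigma(B)$. The existence of $u$ makes these classes proportional, so $\mc{L}_\sigma(A)=\mc{L}_\sigma(B)$. By Theorem \ref{main.lifting}, there is an $F$-linear isogeny $A\to B$. A non-split extension of distinct characters has only scalar endomorphisms, so $u$ is a multiple of the realization of this isogeny.

\emph{Irreducible Weil--Deligne representation.} Here $A$ and $B$ are good. Fix polarizations of $\mc{A}$ and $\mc{B}$ over $E$ inducing complex conjugation on $K$. The Weil group $\mf{W}\subseteq\mf{D}$ acts on $\mc{A}_0$ by $K$-linear quasi-isogenies that preserve the polarization up to rational scalars \cite[\S2]{ST}. The crystalline comparison identifies the Weil--Deligne representation of $\rho_{\mc{A}}|_{\mf{D}}$ with $H_\dR(A)_\sigma$, equipped with this action. It identifies the de Rham filtration at the given embedding of $E$ with $\Fil_\sigma(A)$ (see \cite[Appendix B]{CDT}). The same holds for $\mc{B}$. Thus $u$ induces a filtered isomorphism $u_\dR\colon H_\dR(A)_\sigma\to H_\dR(B)_\sigma$ that intertwines the projective actions of $\mf{W}$. We will show that it is a multiple of a homomorphism with totally real coefficients.

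By Lemma \ref{lemma.norm}, $\mathbb{D}_A=\End_F(A_0)$ is a division algebra of dimension at most $4$ over $F$, with a totally definite norm form. The algebra $\mathbb{D}_A\otimes_FK=\End_K(\mc{A}_0)$ contains the image of $\mf{W}$, so it is not commutative. Hence $\mathbb{D}_A$ is a totally definite quaternion algebra, and so is $\mathbb{D}_B$. A power of Frobenius is central, hence totally real, so $A_0$ and $B_0$ are supersingular. It follows that
\[ \Hom_F(A_0,B_0)\otimes_{F,\sigma}\Qpbar=\Hom\big(H_\dR(A)_\sigma,H_\dR(B)_\sigma\big). \]

We may choose the polarizations before applying Lemma \ref{lemma.real}. Then the Rosati involution on $\mathbb{D}_A\otimes_FK$ is the tensor product of the main involution and complex conjugation. So a similitude is proportional to its complex conjugate, and it lies in $K^\times\mathbb{D}_A^\times$ by Hilbert's Theorem 90. The projective actions of $\mf{W}$ are therefore homomorphisms
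\[ \alpha\colon\mf{W}\to\mathbb{D}_A^\times/F^\times,\qquad\beta\colon\mf{W}\to\mathbb{D}_B^\times/F^\times. \]
Let $Z$ be the $F$-scheme of invertible elements of $\Hom_F(A_0,B_0)$, up to scalars, that conjugate $\alpha$ to $\beta$. It contains the point $u_\dR$. It is a torsor under the centralizer of $\alpha$, which is finite by irreducibility.

At a real place of $F$, view $\alpha$ and $\beta$ as homomorphisms to $\mathrm{SO}(3)$. Let $z\in\mathrm{SO}_3(\mathbb{C})$ be a point of $Z$, with polar decomposition $z=z_0\exp(iY)$. Then $\bar{z}^{-1}z=\exp(2iY)$ centralizes $\alpha$. It thus has finite order, so $Y=0$. Hence all points of $Z$ are totally real.

After enlarging $F$, we conclude that $u_\dR$ is a multiple of the $\sigma$-component of some $v\in\Hom_F(A_0,B_0)$. This $v$ respects $\Fil_\sigma$, so it lifts by Theorem \ref{main.lifting}. The functor taking $u$ to $u_\dR$ is faithful, being exact and dimension preserving. So $u$ is a multiple of the realization of the lift.
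\end{proof}

\subsection{Proof of Theorem \ref{main.rigidity} and its corollaries}

\begin{proof}[Proof of Theorem \ref{main.rigidity}]
By Eichler--Shimura, $\rho_f$ and $\rho_g$ come from abelian varieties of $\GL_2$-type over $\QQ$. As $f$ does not have CM, $\rho_f$ is irreducible on every open subgroup \cite{Ribet}. By local-global compatibility at $p$ \cite{Saito}, its Weil--Deligne representation is irreducible if $f$ is supercuspidal at $p$, and has non-zero monodromy if $f$ is special at $p$. So Theorem \ref{theorem.gl2-type} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main.L}]
The pair $(\ord_p,\log_p)$ identifies $H^1(\QQ_p,\Qpbar(1))$ with $\Qpbar^2$. So $\mc{L}(f)$ is a complete invariant of $\rho_f|_{\mf{G}_{\QQ_p}}$ up to twist, and (1) follows from Theorem \ref{main.rigidity}.

For $\tau\in\mf{G}_{\QQ_p}$ we have $\mc{L}(f^\tau)=\tau\mc{L}(f)$. By (1), $\tau$ fixes $\mc{L}(f)$ if and only if $\rho_f$ and $\rho_{f^\tau}$ are projectively equivalent. Their trace zero adjoint representations are irreducible, so any isomorphism between these is a multiple of an element of $\mathrm{SO}_3=\mathrm{PGL}_2$. Projective equivalence therefore holds if and only if the adjoint representations have the same character. By Chebotarev's theorem, this says that $\tau$ fixes all $a_\ell^2/\epsilon(\ell)$. This proves (2), and (3) follows from (1) and (2).
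\end{proof}

\begin{proof}[Proof of Corollary \ref{main.HT}]
If $f$ has CM, then on an open subgroup $\rho_f$ is a sum of two characters, and the Hodge--Tate line is one of the summands.

Conversely, the Hodge--Tate line is stable under the semilinear action of an open subgroup of $\mf{G}_{\QQ_p}$. If it is algebraic over $\breve{\QQ}_p$ then, as in \cite[\S6.2]{HK1}, it is also stable under the linear action of an open subgroup of inertia. So the set of lines in $\rho_f$ that are stable under some open subgroup of inertia is non-empty. It has at most two elements, since the Hodge--Tate weights are distinct. It is preserved by $\mf{G}_{\QQ_p}$, which acts irreducibly. Hence $\rho_f|_{\mf{G}_{\QQ_p}}$ is induced, and it is isomorphic to its twist by a non-trivial character. If $f$ did not have CM, Theorem \ref{theorem.gl2-type} would make $\rho_f$ isomorphic to its twist by a non-trivial character of finite order. This is impossible, because $\rho_f$ would be irreducible on every open subgroup.
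\end{proof}

\end{document}
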